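\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor={black},citecolor={black},urlcolor={black}]{hyperref}
\usepackage[margin=2.6cm,bmargin=3cm,tmargin=3cm]{geometry}

\newcommand{\supp}{\operatorname{supp}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\PX}{\cP(\X)}
\newcommand{\PY}{\cP(\Y)}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hrho}{\widehat\rho}
\newcommand{\ip}[1]{\langle {#1}\rangle}
\newcommand{\norm}[1]{\| {#1}\|}
\newcommand{\abs}[1]{\lvert#1\rvert}

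\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Discrete optimal transport in almost linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the dynamical optimal transport metric $\W$ on the probability measures over a graph with $n$ vertices, bounded degree and comparable transition rates.
We show that the distance between two measures, an approximate geodesic and an approximate dual potential can be computed to accuracy $\eps$ in time $n^{1+o(1)}\eps^{-O(1)}$.
As a consequence, the Kantorovich distance $W_2$ for the shortest path metric of an arbitrary weighted graph can be approximated within a factor $1+\eps$ in time almost linear in the number of edges.
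The proof rests on two structural results: Hamilton--Jacobi subsolutions can be discretised in time at a rate that does not depend on the graph, and every geodesic splits into local pieces with almost no loss of action.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\X$ be the vertex set of a connected graph with $n$ vertices, $m$ edges and shortest path metric $d$. The standard way to compare two probability measures on $\X$ is the Kantorovich metric
\begin{align*}
 W_p(\mu,\nu)=\bigg(\min_{\Gamma}\sum_{x,y\in\X}d(x,y)^p\,\Gamma(x,y)\bigg)^{1/p},
\end{align*}
where $\Gamma$ runs over the couplings of $\mu$ and $\nu$. For $p=1$ this is a minimum cost flow problem on the graph itself. It can be solved in time $m^{1+o(1)}$, approximately by \cite{She17} and exactly by \cite{CKL22}. For $p=2$, the exponent that is relevant for gradient flows and Ricci curvature, the cost is no longer additive along paths. The problem then has $n^2$ unknowns, however sparse the graph may be.

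There is a second quadratic transport metric on a graph, which is defined in terms of the edges alone. This is the dynamical metric $\W$ of \cite{CHLZ12,Ma11,Mie11}. It turns reversible Markov chains into gradient flows of the entropy, and its geodesics underlie the discrete theory of Ricci curvature \cite{ErMa12,Mie13}. These geodesics are rarely explicit, and much of what is known about them comes from numerical experiments. Here the difficulty is the time variable. Nothing in the definition says how finely time must be resolved, and a scheme that moves mass by one edge per step needs as many steps as the diameter of the graph.

\medskip

This paper addresses the question whether quadratic transport on a graph can be computed essentially as fast as the graph can be read.

Several algorithms for $\W$ are available. Solomon, Rustamov, Guibas and Butscher use cone programming for the harmonic mean \cite{SRGB16}. Erbar, Rumpf, Schmitzer and Simon use proximal splitting, and prove $\Gamma$-convergence of their time discretisation on a fixed graph \cite{ERSS20}. A Newton method is studied in \cite{CCDZ26}. For $W_2$, one can compute all distances and apply \cite{CKL22}, which takes time $(mn)^{1+o(1)}$. Faster methods for general metrics give up accuracy. In particular, Andoni, Paez, Singal and Zhang \cite{APSZ26} solve a flow problem on a spanner with few hops, and lose a factor that depends on its stretch and on the number of hops. For graphs of bounded genus there are fast Sinkhorn iterations \cite{CLPS26}. To our knowledge, no approximation scheme with subquadratic running time was known for either $\W$ or $W_2$, even on unweighted graphs of degree three.

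\medskip

Our main result, Theorem \ref{thm:main}, gives such a scheme with almost linear running time. It applies to every admissible mean, including the logarithmic one. For a reversible Markov chain whose degrees are at most $\kappa$ and whose nonzero rates lie in $[1/\kappa,\kappa]$, it computes $\W^2(\mu,\nu)$ up to an error $\eps(\W^2(\mu,\nu)+1)$ in time
\begin{align*}
 n^{1+o(1)}(\kappa/\eps)^{O(1)}.
\end{align*}
It also returns an approximate geodesic and an approximate dual potential. No assumption is made on the volume growth or the diameter of the graph, or on the regularity of the measures. (In this introduction all numerical data are polynomially bounded.)

The theorem allows the rates to vary slowly over many orders of magnitude. We use this to treat the classical problem. Theorem \ref{thm:W2} states that on \emph{every} weighted graph, without any bound on the degrees, $W_2(\mu,\nu)$ can be computed within a factor $1+\eps$ in time
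\begin{align*}
 m^{1+o(1)}\eps^{-O(1)}.
\end{align*}
In both results the dependence on the size of the graph is optimal up to the $o(1)$. The power of $1/\eps$ is large, and we make no claim about practical performance.

\medskip

The starting point is the work of Erbar, Maas and Wirth \cite{EMW19}. They use Hamilton--Jacobi duality to show that geodesics can be confined to subsets with a retraction property, and they show that such locality fails on a triangle. We prove quantitative counterparts of both their duality and their locality results. Theorem \ref{thm:affine} states that, for every reversible chain, $O(\eps^{-9})$ time steps suffice in the dual problem for a relative error $\eps$. Theorem \ref{thm:local} states that every geodesic can be cut into pieces, each supported in a set of a fixed sparse cover, while the action grows by a factor of at most $1+\eps$. No retraction is needed.

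The algorithm learns these pieces by the multiplicative weights method \cite{AHK12}, and the errors it makes on the way are corrected by a minimum cost flow. The idea of turning a crude approximation into an accurate one in this manner comes from the work on $W_1$ \cite{She17}. Sparse covers are due to Awerbuch and Peleg \cite{AP90}, and the flow problems are solved by the algorithm of \cite{CKL22}.

\subsection*{Structure of the paper}
Section \ref{sec:prelim} fixes the setting. The time discretisation of the dual problem is carried out in Section \ref{sec:dual}, and the decomposition of geodesics in Section \ref{sec:local}. Section \ref{sec:algorithm} contains the algorithm and the proof of the main result. In Section \ref{sec:W2} we deduce the result for $W_2$.

\section{The discrete transport distance}
\label{sec:prelim}

We use the framework of \cite{EMW19}. A \emph{Markov triple} $(\X,Q,\pi)$ consists of a set $\X$ with $n\geq2$ points and irreducible transition rates $Q$ that are reversible with respect to $\pi$. Its \emph{edges} are the pairs $e=\{x,y\}$ of distinct points with $Q(x,y)>0$. We fix an \emph{admissible mean}, that is, a continuous function $\Lambda:\R_+^2\to\R_+$ which is smooth on $(0,\infty)^2$, symmetric, $1$-homogeneous, concave and non-decreasing, with $\Lambda(1,1)=1$. Such a mean lies between the minimum and the maximum of its arguments.

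For $\rho\in\R_+^\X$ and an edge $e=\{x,y\}$ we write
\begin{align*}
 \abs\rho=\rho(\X)\;,\qquad \rho(e)=\rho(x)+\rho(y)\;,\qquad
 \hrho(e)=\Lambda\big(\rho(x)Q(x,y),\rho(y)Q(y,x)\big)\;.
\end{align*}
Vector fields $V$ are anti-symmetric and supported on edges. We set $\nabla f(x,y)=f(y)-f(x)$ and $\nabla\cdot V(x)=\sum_yV(x,y)$. In sums over $e$, each edge appears once with an arbitrary orientation, so that $\sum_e\nabla f(e)V(e)=-\ip{f,\nabla\cdot V}$ for the Euclidean inner product. Let
\begin{align*}
 \A(\rho,V)=\sum_e\frac{V(e)^2}{\hrho(e)}\;,\qquad
 \norm{\nabla f}_\rho^2=\sum_e\hrho(e)\,\nabla f(e)^2\;,
\end{align*}
where $0/0=0$ and $a/0=\infty$ for $a>0$. The action $\A$ is jointly convex and $1$-homogeneous.

For $\mu,\nu\in\PX$, the quantity $\W^2(\mu,\nu)$ is the minimum of $\int_0^1\A(\mu_t,V_t)\dd t$ over all curves in $\PX$ from $\mu$ to $\nu$ that satisfy $\dot\mu_t+\nabla\cdot V_t=0$. The minimisers are the constant speed geodesics \cite{ErMa12,EMW19}. A function $\psi\in H^1((0,1);\R^\X)$ is a \emph{Hamilton--Jacobi subsolution} if, for a.e.\ $t$,
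\begin{align}\label{eq:HJ}
 \ip{\dot\psi_t,\rho}+\tfrac12\norm{\nabla\psi_t}_\rho^2\leq0\qquad\text{for all }\rho\in\R_+^\X\;.
\end{align}

\begin{theorem}[{\cite[Theorem 3.3]{EMW19}}, see also \cite{GLM19}]\label{thm:duality}
For $\mu,\nu\in\PX$, the supremum of $\ip{\psi_1,\nu}-\ip{\psi_0,\mu}$ over all subsolutions equals $\frac12\W^2(\mu,\nu)$. It suffices to consider subsolutions of class $C^1$.
\end{theorem}

In particular, $\W^2$ is jointly convex. We now describe the chains to which the algorithm applies.

\begin{definition}[Graded triple]\label{def:graded}
Let $\kappa,U\geq2$ be integers. A \emph{$(\kappa,U)$-triple} is a Markov triple in which every point has at most $\kappa$ neighbours, together with edge lengths $\ell(e)\in\{1,\dots,U\}$ such that
\begin{align*}
 \kappa^{-1}\leq Q(x,y)\,\ell(e)^2\leq\kappa\qquad\text{whenever }e=\{x,y\}\text{ is an edge}\;.
\end{align*}
The path metric of these lengths is denoted by $d$. For $\gamma\in(0,1]$, the triple is \emph{$\gamma$-graded around} $\mu\in\PX$ if $\ell(e)\leq1+\gamma\, d(x,\supp\mu)$ for all edges $e$ and all $x\in e$.
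\end{definition}

\begin{example}[Bounded geometry]\label{ex:bounded}
Suppose that the degrees are at most $\kappa$ and that the nonzero rates lie in $[1/\kappa,\kappa]$. Taking $\ell\equiv1$ gives a triple that is $\gamma$-graded around every measure, for every $\gamma$. This covers simple random walk on any graph of maximal degree $\kappa$. It also covers spin flip dynamics on $\{0,1\}^k$ with rates bounded above and below, for which $\kappa=O(\log n)$.
\end{example}

In a $(\kappa,U)$-triple we have, for $e=\{x,y\}$,
\begin{align}\label{eq:mobility}
 \kappa^{-1}\min\{\rho(x),\rho(y)\}\leq\ell(e)^2\,\hrho(e)\leq\kappa\,\rho(e)\;.
\end{align}
By reparametrisation, $\W$ is bounded by the length $\int\sqrt{\A}\dd t$ of any connecting curve. Linear interpolation thus gives $\W(\delta_x,\delta_y)\leq\sqrt{8\kappa}\,\ell(e)$. The triangle inequality and convexity then yield
\begin{align}\label{eq:diameter}
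 \W(\alpha,\beta)\leq\sqrt{8\kappa}\,\max\{d(x,y):x\in\supp\alpha,\ y\in\supp\beta\}\;.
\end{align}

The letter $c$ denotes universal constants. For a $(\kappa,U)$-triple we put
\begin{align*}
 \Theta=\kappa\log_2(nU)\geq4\;,
\end{align*}
and we write $a\lesssim a'$ if $a\leq\Theta^ca'$.

\section{Duality with finitely many time steps}
\label{sec:dual}

In this section the Markov triple is arbitrary. We show that nearly optimal subsolutions can be chosen piecewise affine in time, with a number of pieces that depends only on the relative accuracy. They come with a function $h$, which should be thought of as the square of the local speed of the transport.

\begin{theorem}[Piecewise affine subsolutions]\label{thm:affine}
Let $\alpha,\beta\in\PX$, let $\theta\in(0,\frac14]$, and let $N\geq10^6\theta^{-9}$ be an integer. There exist $\phi_0,\dots,\phi_N\in\R^\X$ and $h\in\R^\X_+$ such that, with $u_k=N(\phi_{k-1}-\phi_k)$,
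\begin{enumerate}
\item[(i)] $\frac12\norm{\nabla\phi_j}_\rho^2\leq\ip{u_k,\rho}$ for $1\leq k\leq N$, $j\in\{k-1,k\}$ and $\rho\in\R_+^\X$;
\item[(ii)] $\ip{\phi_N,\beta}-\ip{\phi_0,\alpha}\geq(\frac12-4\theta)\W^2(\alpha,\beta)$;
\item[(iii)] $0\leq u_k\leq17\theta^{-3}h$, and $\norm{\nabla h}_\rho^2\leq8\ip{h,\rho}$ for $\rho\in\R_+^\X$;
\item[(iv)] $\ip{h,\rho}\leq2\W^2(\alpha,\beta)+4\W^2(\alpha,\rho)$ for $\rho\in\PX$.
\end{enumerate}
\end{theorem}

By convexity, (i) says that the piecewise affine interpolation of the $\phi_j$ is a subsolution.

\begin{proof}
Write $\W=\W(\alpha,\beta)$. We may assume that $\W>0$. Take a $C^1$ subsolution $\psi$ with $\ip{\psi_1,\beta}-\ip{\psi_0,\alpha}\geq(\frac12-\theta)\W^2$. By \eqref{eq:HJ}, the function $v_t=-\dot\psi_t$ is nonnegative.

\emph{Step 1: the function $h$.} Let $w(t)=t^2(1-t)^2$ and
\begin{align*}
 h=\int_0^1w(t)v_t\dd t=\int_0^1w'(t)\psi_t\dd t=-\int_0^1w'(t)(\psi_0-\psi_t)\dd t\;.
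\end{align*}
Since $(w')^2\leq4w$, the second expression and \eqref{eq:HJ} give
\begin{align}\label{eq:grad-h}
 \norm{\nabla h}_\rho^2\leq\int_0^1w'(t)^2\norm{\nabla\psi_t}_\rho^2\dd t\leq8\ip{h,\rho}\;.
\end{align}
For $s<1$, the function $t\mapsto(1-s)\psi_{s+(1-s)t}$ is a subsolution. Hence $\ip{\psi_1,\beta}-\ip{\psi_s,\alpha}\leq\W^2/(2(1-s))$ by Theorem \ref{thm:duality}. Subtracting the nonnegative number $\ip{\psi_1,\beta}-\ip{\psi_0,\alpha}$, we find
\begin{align*}
 0\leq\ip{\psi_0-\psi_s,\alpha}\leq\frac{\W^2}{2(1-s)}\;.
\end{align*}
As $\abs{w'(s)}\leq2(1-s)$, the third expression for $h$ yields $\ip{h,\alpha}\leq\W^2$. Along a geodesic $(\rho_t)$ from $\alpha$ to $\rho$, the Cauchy--Schwarz inequality and \eqref{eq:grad-h} give $\ddt\ip{h,\rho_t}\leq\sqrt{8\ip{h,\rho_t}}\,\W(\alpha,\rho)$. Therefore $\sqrt{\ip{h,\rho}}\leq\W+\sqrt2\,\W(\alpha,\rho)$, which proves (iv).

\emph{Step 2: averaging in time.} For $t\in[0,1]$, let $I_t$ be the interval of length $\theta$ centred at $\theta+(1-2\theta)t$, and set
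\begin{align*}
 \bar\psi_t=\frac{1-2\theta}{\theta}\int_{I_t}\psi_s\dd s\;.
\end{align*}
By Jensen's inequality $\bar\psi$ is a subsolution. Since $\psi$ is non-increasing in time,
\begin{align}\label{eq:value-bar}
 \ip{\bar\psi_1,\beta}-\ip{\bar\psi_0,\alpha}\geq(1-2\theta)(\tfrac12-\theta)\W^2\;.
\end{align}
All $I_t$ lie in $I=[\frac\theta2,1-\frac\theta2]$, where $w\geq\theta^2/16$. Thus $\int_Iv_s\dd s\leq16\theta^{-2}h$. For $\abs{t-t'}\leq1/N$ the symmetric difference of $I_t$ and $I_{t'}$ has measure at most $2/N$. Using \eqref{eq:HJ} and Cauchy--Schwarz, we obtain
\begin{align*}
 -\partial_t\bar\psi_t\leq\frac{16}{\theta^3}h\;,\qquad
 \norm{\nabla\bar\psi_t}_\rho^2\leq\frac{32}{\theta^3}\ip{h,\rho}\;,\qquad
 \norm{\nabla\bar\psi_t-\nabla\bar\psi_{t'}}_\rho^2\leq\frac{64}{\theta^4N}\ip{h,\rho}\;.
\end{align*}
Put $\bar u_k=N(\bar\psi_{(k-1)/N}-\bar\psi_{k/N})$ and let $j\in\{k-1,k\}$. We apply the inequality $\frac12\norm{a}^2\leq\frac12\norm{a'}^2+\norm a\norm{a-a'}$ with $a=\nabla\bar\psi_{j/N}$ and $a'=\nabla\bar\psi_t$, and average over $t\in[\frac{k-1}N,\frac kN]$. This gives
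\begin{align}\label{eq:almost}
 \tfrac12\norm{\nabla\bar\psi_{j/N}}_\rho^2
 \leq\ip{\bar u_k,\rho}+46\,\theta^{-7/2}N^{-1/2}\ip{h,\rho}
 \leq\ip{\bar u_k,\rho}+\tfrac\theta{16}\ip{h,\rho}\;.
\end{align}

\emph{Step 3: removing the error.} Define $\phi_j=(1-\theta)\bar\psi_{j/N}-\theta\frac{j}{8N}h$. Then $u_k=(1-\theta)\bar u_k+\frac\theta8h$, which completes the proof of (iii). By convexity, \eqref{eq:grad-h} and \eqref{eq:almost},
\begin{align*}
 \tfrac12\norm{\nabla\phi_j}^2_\rho
 \leq\tfrac{1-\theta}2\norm{\nabla\bar\psi_{j/N}}_\rho^2+\tfrac\theta{128}\norm{\nabla h}_\rho^2
 \leq(1-\theta)\ip{\bar u_k,\rho}+\tfrac\theta8\ip{h,\rho}\;,
\end{align*}
which is (i). Finally, (ii) follows from \eqref{eq:value-bar} and the bound $\ip{h,\beta}\leq6\W^2$ contained in (iv).
\end{proof}

\section{Localisation of optimal curves}
\label{sec:local}

An optimal coupling for $W_2$ is easy to localise: each pair $(x,y)$ is assigned to a ball of radius about $d(x,y)$. A $\W$-geodesic has no particles to sort in this way, because the action of an edge depends nonlinearly on the masses at both ends. We use a partition of unity instead. Its local scale is chosen by a stopping rule of Calder\'on--Zygmund type.

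Throughout this section, $\eps\in(0,1]$ and $\gamma=\eps\Theta^{-c_0}$, where $c_0$ is a large universal constant. The constants implicit in $\lesssim$ do not depend on $c_0$. We fix $\mu\in\PX$ and a $(\kappa,U)$-triple that is $\gamma$-graded around $\mu$. The \emph{scales} are the numbers
\begin{align*}
 r=2^jr_0\;,\qquad r_0=\lceil1/\gamma\rceil\;,\qquad0\leq j\leq\lceil\log_2(9\kappa^2nU)\rceil\;.
\end{align*}
The following covering lemma is standard \cite{AP90}. We recall the construction by exponential shifts, which is due to \cite{MPX13}.

\begin{lemma}[Sparse covers]\label{lem:cover}
There is $1\leq b\lesssim1$ such that one can compute, in time $\lesssim n$ and with probability at least $1-n^{-2}$, a family of subsets of $\X$ for each scale $r$ with the following properties. Every closed ball of radius $r$ is contained in one of the sets, each set has diameter at most $br$, and each point lies in at most $b$ sets. At the largest scale the family is $\{\X\}$.
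\end{lemma}

\begin{proof}
Let $(T_v)_{v\in\X}$ be independent exponential variables of mean $r$. Partition $\X$ by assigning $x$ to the point $v$ that minimises $d(v,x)-T_v$. This takes one run of Dijkstra's algorithm, and the cells have diameter at most $2\max_vT_v$. By lack of memory, the minimiser for a given $x$ wins by more than $2r$ with probability at least $\exp(-2)$. In that case the ball of radius $r$ around $x$ lies in one cell. Now take $c\log(\kappa nU)$ independent partitions at each scale and apply a union bound.
\end{proof}

We fix such families and call their members \emph{clusters}. A cluster $C$ is labelled by its scale $r_C$, so equal sets of different scales count as different clusters. Each point lies in $\lesssim1$ clusters. For $s>0$ let
\begin{align*}
 C^s=\{x:d(x,\X\setminus C)\geq sr_C\}\;,
\end{align*}
with $d(x,\emptyset)=\infty$. At each scale the sets $C^1$ cover $\X$. If $\mu(C)>0$ and an edge $e$ meets $C$, then the grading gives
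\begin{align}\label{eq:short}
 \ell(e)\leq1+\gamma br_C\leq\gamma(1+b)r_C\leq r_C/4\;.
\end{align}

Let $\nu\in\PX$, and let $(\mu_t,V_t)$ be a geodesic from $\mu$ to $\nu$. Write $\W=\W(\mu,\nu)$ and $a_t(e)=V_t(e)^2/\widehat\mu_t(e)$. We define the energy and the flux of an edge by
\begin{align*}
 E(e)=\int_0^1\big(a_t(e)+\ell(e)^2\mu_t(e)\big)\dd t\;,\qquad F(e)=\int_0^1\abs{V_t(e)}\dd t\;.
\end{align*}
For $S\subseteq\X$, let $E[S]$ be the sum of $E(e)$ over the edges that meet $S$. For a cluster $C$ put
\begin{align*}
 M(C)=\mu(C)+r_C^{-2}E[C]\;.
\end{align*}
The next lemma says that mass which is found deep inside a cluster either started in the cluster or has spent energy there.

\begin{lemma}\label{lem:mass}
We have $E[\X]\leq8\kappa^3(\W^2+1)$. For every cluster $C$ and every $t\in[0,1]$,
\begin{align*}
 \mu_t(C^{1/4})\lesssim M(C)\;,\qquad
 \sum_{e\,:\,e\cap C^{1/2}\neq\emptyset}\frac{\ell(e)}{r_C}F(e)\lesssim M(C)\;.
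\end{align*}
\end{lemma}

\begin{proof}
Let $g\geq0$ be $1$-Lipschitz, and let $e=\{x,y\}$ have length $\ell$. By \eqref{eq:mobility},
\begin{align}\label{eq:flux}
 \ell\,\abs{V_t(e)}\leq\sqrt{\kappa\, a_t(e)\,\mu_t(e)}\;.
\end{align}
Moreover, $\mu_t(e)(g(x)+g(y))^2\leq8\big(\mu_t(x)g(x)^2+\mu_t(y)g(y)^2\big)+2\ell^2\mu_t(e)$. Young's inequality therefore gives
\begin{align*}
 \abs{V_t(e)\,\nabla g^2(e)}\leq2\kappa^2a_t(e)+\frac{\mu_t(x)g(x)^2+\mu_t(y)g(y)^2}\kappa+\frac{\ell^2\mu_t(e)}{4\kappa}\;.
\end{align*}
Summing over the edges that meet the support of $g$, we get
\begin{align}\label{eq:gronwall}
 \ddt\ip{g^2,\mu_t}\leq\ip{g^2,\mu_t}+\sum_{e\,:\,e\cap\supp g\neq\emptyset}\Big(2\kappa^2a_t(e)+\frac{\ell(e)^2\mu_t(e)}{4\kappa}\Big)\;.
\end{align}
First take $g=1+d(\cdot,\supp\mu)$. The grading implies $\sum_e\ell(e)^2\mu_t(e)\leq\kappa\ip{g^2,\mu_t}$. Gronwall's lemma then gives $\ip{g^2,\mu_t}\leq\frac72(1+2\kappa^2\W^2)$, and the bound on $E[\X]$ follows.

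Next take $g=\min\{d(\cdot,\X\setminus C),r\}$ with $r=r_C$. Then \eqref{eq:gronwall} gives $\ip{g^2,\mu_t}\lesssim r^2\mu(C)+E[C]$, which is the bound on the mass.

Finally, \eqref{eq:flux} implies $\ell(e)\abs{V_t(e)}/r\leq\kappa a_t(e)/r^2+\mu_t(e)$. An edge that meets $C^{1/2}$ is either contained in $C^{1/4}$ or has length at least $r/4$. For edges of the first kind, the sum of the $\mu_t(e)$ is at most $\kappa\mu_t(C^{1/4})$. For edges of the second kind, $\mu_t(e)\leq16\ell(e)^2\mu_t(e)/r^2$. Integration in $t$ completes the proof.
\end{proof}

Call a cluster \emph{good} if $\mu(C)>0$ and $E[C]\leq r_C^2\mu(C)$, and \emph{bad} otherwise. By \eqref{eq:diameter} and Lemma \ref{lem:mass} we have $E[\X]\leq(9\kappa^2nU)^2$, so the cluster of the largest scale is good. Furthermore,
\begin{align}\label{eq:good-bad}
 M(C)\leq2\mu(C)\quad\text{if $C$ is good}\;,\qquad
 \sum_{C\text{ bad}}r_C^2M(C)\leq2\sum_CE[C]\lesssim\W^2+1\;.
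\end{align}

\begin{lemma}[Partition of unity]\label{lem:partition}
There are functions $\chi_C\geq0$ with $\sum_C\chi_C=1$ such that the following holds, where $s(e)=\sum_C\abs{\nabla\chi_C(e)}$.
\begin{enumerate}
\item[(i)] If $\chi_C(x)>0$, then $C$ is good and $x\in C^{1/2}$. If moreover $r_C>r_0$, then $x\in D^1$ for a bad cluster $D$ of scale $r_C/2$.
\item[(ii)] $s(e)\leq\eps$ for every edge $e$.
\item[(iii)] $\sum_{e\,:\,e\cap C^{1/2}\neq\emptyset}s(e)F(e)\lesssim M(C)$ for every cluster $C$, good or bad.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi_C=\min\{1,(2d(\cdot,\X\setminus C)/r_C-1)_+\}$. This function is $(2/r_C)$-Lipschitz, equals $1$ on $C^1$, and vanishes outside $C^{1/2}$. List the good clusters as $C_1,C_2,\dots$ in order of non-decreasing scale, and set
\begin{align*}
 \chi_{C_j}=\min\{1,\xi_{C_1}+\dots+\xi_{C_j}\}-\min\{1,\xi_{C_1}+\dots+\xi_{C_{j-1}}\}\;.
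\end{align*}
For bad clusters set $\chi_C=0$. Then $0\leq\chi_C\leq\xi_C$. The sum of the $\chi_C$ is $1$, since the last good cluster is $\X$. If $\chi_C(x)>0$, then no good cluster $D$ of smaller scale has $x\in D^1$. This proves (i).

Only $\lesssim1$ terms in the sum defining $s(e)$ are nonzero, and each of them is at most $2\sum_{D\text{ good}}\abs{\nabla\xi_D(e)}$. Hence
\begin{align}\label{eq:s}
 s(e)\lesssim\sum_{D\text{ good}\,:\,e\cap D^{1/2}\neq\emptyset}\frac{\ell(e)}{r_D}\;.
\end{align}
By \eqref{eq:short} this is $\lesssim\gamma$, which gives (ii) if $c_0$ is large.

To prove (iii), insert \eqref{eq:s} into the sum. The clusters $D$ with $r_D\geq r_C/(4b)$ contribute $\lesssim M(C)$ in total, by Lemma \ref{lem:mass} for $C$. Suppose that a cluster $D$ with $r_D<r_C/(4b)$ contributes. Then some edge meets both $C^{1/2}$ and $D^{1/2}$, and by \eqref{eq:short} this edge is contained in $D$. Since $D$ has diameter less than $r_C/4$, it follows that $D\subseteq C$. By Lemma \ref{lem:mass} for $D$, its contribution is $\lesssim M(D)\leq2\mu(D)$. The claim follows from $\sum_{D\subseteq C}\mu(D)\lesssim\mu(C)$.
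\end{proof}

We now cut the geodesic in time as well. Fix an integer $N\geq1$, and let $\cI$ be the set of triples
\begin{align*}
 p=(k,i,C)\;,\qquad1\leq k\leq N\;,\quad i\in\{0,1\}\;,\quad C\text{ a cluster with }\mu(C)>0\;.
\end{align*}
In any expression involving $p$, the letters $k,i,C$ refer to its components, and $r=r_C$. A \emph{potential} is a family $\phi=(\phi_{k,i})$ of functions on $\X$ such that
\begin{align*}
 u_k:=N(\phi_{k,0}-\phi_{k,1})\geq0\qquad\text{for }1\leq k\leq N\;.
\end{align*}
It represents a function that is affine on each interval $[\frac{k-1}N,\frac kN]$ and may jump between intervals. We call it \emph{monotone} if $\phi_{k,1}\geq\phi_{k+1,0}$ for all $k<N$. For $\rho\in\R_+^\X$ and $\sigma\in\R^\X$ we write $\norm{(\rho,\sigma)}=\abs\rho+\sum_x\abs{\sigma(x)}$.

\begin{theorem}[Decomposition of geodesics]\label{thm:local}
Let $K=\lceil\Theta^cNr_0^2\rceil$ with $c$ a sufficiently large universal constant. For every $\nu\in\PX$ there exist, for $p\in\cI$, measures $\rho_p$ on $C$ and vector fields $V_p$ on the edges contained in $C$ such that, with $\sigma_p=-\nabla\cdot V_p$,
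\begin{enumerate}
\item[(i)] $\sum_p\A(\rho_p,V_p)\leq(1+\eps)\W^2(\mu,\nu)$;
\item[(ii)] $\sum_p\big(\ip{\phi_{k,i},\sigma_p}-\ip{u_k,\rho_p}\big)\geq\ip{\phi_{N,1},\nu}-\ip{\phi_{1,0},\mu}$ for every monotone potential $\phi$;
\item[(iii)] $\norm{(\rho_p,\sigma_p)}\leq K\mu(C)$ for all $p$, and $\sum_pr^2\norm{(\rho_p,\sigma_p)}\leq K(\W^2(\mu,\nu)+1)$.
\end{enumerate}
\end{theorem}

\begin{proof}
With the weights $\omega_{k,0}(t)=k-Nt$ and $\omega_{k,1}=1-\omega_{k,0}$, let
\begin{align*}
 (\rho_{k,i},V_{k,i})=\int_{(k-1)/N}^{k/N}\omega_{k,i}(t)\,(\mu_t,V_t)\dd t\;,\qquad\sigma_{k,i}=-\nabla\cdot V_{k,i}\;.
\end{align*}
Jensen's inequality gives $\sum_{k,i}\A(\rho_{k,i},V_{k,i})\leq\W^2$. Integrating the continuity equation by parts, we find
\begin{align}\label{eq:sigma}
 \sigma_{k,0}=N(\rho_{k,0}+\rho_{k,1})-\mu_{(k-1)/N}\;,\qquad
 \sigma_{k,1}=\mu_{k/N}-N(\rho_{k,0}+\rho_{k,1})\;.
\end{align}
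For $e=\{x,y\}$ we have $\sum_C\min\{\chi_C(x),\chi_C(y)\}=1-s(e)/2$. Thus
\begin{align*}
 \bar\chi_C(e)=\frac{\min\{\chi_C(x),\chi_C(y)\}}{1-s(e)/2}
\end{align*}
is a partition of unity on the edges. We define $\rho_p=\chi_C\rho_{k,i}$ and $V_p=\bar\chi_CV_{k,i}$.

Monotonicity and homogeneity of $\Lambda$ give $\hrho_p(e)\geq(1-s(e)/2)\bar\chi_C(e)\hrho_{k,i}(e)$. As $s(e)\leq\eps\leq1$, it follows that $\sum_C\A(\rho_p,V_p)\leq(1+\eps)\A(\rho_{k,i},V_{k,i})$. This proves (i).

By \eqref{eq:sigma}, the sum in (ii) equals $\sum_k\big(\ip{\phi_{k,1},\mu_{k/N}}-\ip{\phi_{k,0},\mu_{(k-1)/N}}\big)$. So (ii) follows from the monotonicity of $\phi$.

For (iii), fix $k$ and $i$. If $x\in e$, the difference $\bar\chi_C(e)-\chi_C(x)$ is at most $2s(e)$ in absolute value, and it vanishes when $\chi_C(x)=0$. Consequently,
\begin{align*}
 \norm{(\rho_p,\sigma_p)}\leq\Omega(\supp\chi_C)\;,\qquad
 \Omega(x):=\rho_{k,i}(x)+\abs{\sigma_{k,i}(x)}+2\sum_{e\ni x}s(e)F(e)\;.
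\end{align*}
From \eqref{eq:sigma}, Lemma \ref{lem:mass} and Lemma \ref{lem:partition}(iii) we obtain $\Omega(D^{1/2})\lesssim M(D)$ for every cluster $D$. The first bound in (iii) now follows from Lemma \ref{lem:partition}(i) and \eqref{eq:good-bad}. Taking for $D$ the cluster of the largest scale, we also see that $\Omega(\X)\lesssim1$. Using Lemma \ref{lem:partition}(i) and \eqref{eq:good-bad} again,
\begin{align*}
 \sum_Cr_C^2\,\Omega(\supp\chi_C)\leq b\,r_0^2\,\Omega(\X)+4b\sum_{D\text{ bad}}r_D^2\,\Omega(D^1)\lesssim r_0^2+\W^2\;.
\end{align*}
Summation over $k$ and $i$ gives the second bound.
\end{proof}

\section{Computation of optimal curves}
\label{sec:algorithm}

We count arithmetic operations, exponential samples, and evaluations of $\Lambda$ and its first derivatives at unit cost.

\begin{theorem}[Discrete transport in almost linear time]\label{thm:main}
There are a universal constant $c_1$ and a randomised algorithm with the following properties. The input consists of $\eps\in(0,\frac12]$, an integer $J\geq1$, a $(\kappa,U)$-triple, and $\mu,\nu\in\PX$ with a common denominator at most $U$, such that the triple is $\eps\Theta^{-c_1}$-graded around $\mu$. The running time is
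\begin{align*}
 n^{1+o(1)}\big(\kappa J\eps^{-1}\log U\big)^{O(1)}\;.
\end{align*}
Write $\W=\W(\mu,\nu)$. With probability at least $1-1/n$, the algorithm returns
\begin{enumerate}
\item[(i)] a number $w$ with $\abs{w-\W^2}\leq\eps(\W^2+1)$;
\item[(ii)] measures $\mu=\mu^0,\mu^1,\dots,\mu^J=\nu$ in $\PX$ with
\begin{align*}
 J\sum_{j=1}^J\W^2(\mu^{j-1},\mu^j)\leq\W^2+\eps(\W^2+1)\;;
\end{align*}
\item[(iii)] a function $\psi\in\R^\X$ such that, for all $\nu'\in\PX$,
\begin{align*}
 \tfrac12\W^2(\mu,\nu')\geq\tfrac12\W^2+\ip{\psi,\nu'-\nu}-\eps(\W^2+1)\;.
\end{align*}
\end{enumerate}
\end{theorem}

\begin{remark}
The grading condition is automatic in Example \ref{ex:bounded}. The left-hand side in (ii) is always at least $\W^2$, with equality exactly for equally spaced points on a geodesic. Since $\norm{\nabla\mathbf 1_S}_\rho\leq\kappa$ for $\rho\in\PX$, we have $\W\geq\kappa^{-1}\max_S\abs{\mu(S)-\nu(S)}$. The additive part of the error therefore matters only if $\mu$ and $\nu$ are close in total variation. We do not know whether it can be removed, or whether the polynomial dependence on $\kappa$ can be avoided.
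\end{remark}

The algorithm relies on the following consequence of \cite[Theorem 1.1]{CKL22}.

\begin{theorem}[Minimum cost flow]\label{thm:flow}
Consider the problem of maximising a linear function of $y$ minus a sum of terms $q\,(y_a-y_{a'}-s)_+$ with $q\geq0$, subject to constraints of the form $y_a-y_{a'}\leq s$. Suppose that there are at most $S$ variables, terms and constraints, that all data are integers bounded by $U'$, and that the maximum is finite. Then a maximiser and optimal Lagrange multipliers can be computed with high probability in time $S^{1+o(1)}(\log U')^{O(1)}$.
\end{theorem}

Indeed, the dual linear programme is a minimum cost flow problem. It has an arc of capacity $q$ and cost $s$ for each term, and an uncapacitated arc of cost $s$ for each constraint. An optimal flow provides the multipliers. A maximiser is obtained from shortest paths in the residual network, for instance by \cite{BNW22}. Since optimality can be checked in linear time, a failed call can be detected and repeated.

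Here is the idea behind the algorithm. If we knew the pieces $(\rho_p,\sigma_p)$ of Theorem \ref{thm:local}, the fields $V_p$ could be found by solving a separate flow problem in each cluster. So we guess the pieces and let an adversary test the guess. He uses a function $f_p$ on each cluster to measure the action, and a global potential $\phi$ to test the continuity equation. For a guess to improve quickly, the adversary's influence on a piece of scale $r$ must be of order $r^2$ per unit of mass. We enforce this by truncation. Theorem \ref{thm:affine} will show that he remains strong enough after truncation.

\subsection*{The game}
Let $\eps\leq\frac1{20}$, and adopt the setting of Section \ref{sec:local} with $N=J\lceil10^6\eps^{-9}\rceil$. Let $K$ be as in Theorem \ref{thm:local}. An integer $L$ will be chosen in Lemma \ref{lem:lower}, and we set
\begin{align*}
 \delta=\lceil2\kappa^2KL/\eps\rceil^{-1}\;,\qquad R=\kappa^2L^2/\delta\;.
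\end{align*}
Choose a point $x_C$ in each cluster. The \emph{atoms} of $p\in\cI$ are the pairs
\begin{align*}
 (0,0)\;,\qquad(\delta_x,0)\quad(x\in C)\;,\qquad\big(0,\pm(\delta_x-\delta_{x_C})\big)\quad(x\in C\setminus\{x_C\})\;,
\end{align*}
where $\delta_x$ is the Dirac mass at $x$. Let $Z_p$ be $K\mu(C)$ times their convex hull, and let $Z=\prod_pZ_p$. Every $(\rho,\sigma)\in Z_p$ satisfies
\begin{align}\label{eq:osc}
 \abs{\ip{g,\sigma}}\leq K\mu(C)\osc_Cg\;,\qquad\text{where }\osc_Cg=\max_Cg-\min_Cg\;.
\end{align}
A piece $(\rho_p,\sigma_p)$ from Theorem \ref{thm:local} is a nonnegative combination of nonzero atoms with total coefficient at most $\norm{(\rho_p,\sigma_p)}$. In particular, it belongs to $Z_p$.

A family $f=(f_p)_{p\in\cI}$ of functions $f_p:C\to\R$ is \emph{admissible} if
\begin{align*}
 \osc_Cf_p\leq Lr^2\qquad\text{and}\qquad\abs{\nabla f_p(e)}\leq Lr\ell(e)\quad\text{for all edges }e\subseteq C\;.
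\end{align*}
We need a Lipschitz version of the mean and a piecewise linear version of the square. For $e=\{x,y\}\subseteq C$, put
\begin{align*}
 \hrho^{\,\delta}(e)&=\Lambda\big((\rho(x)+\delta\rho(y))Q(x,y),\,(\rho(y)+\delta\rho(x))Q(y,x)\big)\;,\\
 \Psi_{p,e}(a)&=\max\big\{va-\tfrac12v^2\,:\,v\in\delta r\ell(e)\Z,\ \abs v\leq Lr\ell(e)\big\}\;.
\end{align*}
Then $0\leq\Psi_{p,e}(a)\leq\frac12a^2$, and $\Psi_{p,e}(a)\geq\frac12a^2-\delta^2r^2\ell(e)^2$ for $\abs a\leq Lr\ell(e)$. For $z_p=(\rho,\sigma)\in Z_p$, a potential $\phi$ and an admissible $f$, define
\begin{align*}
 H_p(z_p;\phi,f)&=\ip{\min\{u_k,Lr^2\},\rho}+\kappa\delta Lr^2\abs\rho+\ip{f_p-\phi_{k,i},\sigma}-\sum_{e\subseteq C}\hrho^{\,\delta}(e)\,\Psi_{p,e}(\nabla f_p(e))\;,\\
 \Pi_p(\phi)&=K\mu(C)\,(\osc_C\phi_{k,i}-Lr^2)_+\;.
\end{align*}
The function $H_p$ is convex in $z_p$. The payoff of the game is
\begin{align*}
 \cL(z;\phi,f)=\ip{\phi_{N,1},\nu}-\ip{\phi_{1,0},\mu}+\sum_p\big(H_p(z_p;\phi,f)-2\Pi_p(\phi)\big)\;.
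\end{align*}
Let $\Phi(z)$ be its supremum over all monotone $\phi$ and admissible $f$. For a sequence $\mathbf m=(m_0,\dots,m_N)$ of measures with $m_0=\mu$ and $m_N=\nu$, we also consider the Lagrangian
\begin{align*}
 \cL_{\mathbf m}(z;\phi,f)&=\cL(z;\phi,f)+\sum_{k=1}^{N-1}\ip{\phi_{k,1}-\phi_{k+1,0},m_k}\\
 &=\sum_{k=1}^N\big(\ip{\phi_{k,1},m_k}-\ip{\phi_{k,0},m_{k-1}}\big)+\sum_p(H_p-2\Pi_p)\;.
\end{align*}

\begin{lemma}[Lower bound]\label{lem:lower}
One can choose $L\leq(\Theta J/\eps)^{c}$ such that the following holds. Let $\mathbf m$ be a sequence in $\PX$ from $\mu$ to $\nu$, and put
\begin{align*}
 \mu^j=m_{jN/J}\;,\qquad G(\mathbf m)=J\sum_{j=1}^J\W^2(\mu^{j-1},\mu^j)\;.
\end{align*}
Then there are a potential $\phi$ and an admissible $f$ such that $\cL_{\mathbf m}(z;\phi,f)\geq(\frac12-5\eps)G(\mathbf m)$ for all $z\in Z$.
\end{lemma}

\begin{proof}
Write $G=G(\mathbf m)$. For each $j$, apply Theorem \ref{thm:affine} to $(\mu^{j-1},\mu^j)$ with $\theta=\eps$ and $N/J$ steps. This gives functions $\phi^j_l$ and $h^j$. For $k=(j-1)N/J+l$ with $1\leq l\leq N/J$, set $\phi_{k,0}=J\phi_{l-1}^j$, $\phi_{k,1}=J\phi^j_l$ and $h_k=h^j$. Then
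\begin{align}\label{eq:test}
 \tfrac12\norm{\nabla\phi_{k,i}}_\rho^2\leq\ip{u_k,\rho}\;,\qquad0\leq u_k\leq17J^2\eps^{-3}h_k\;,\qquad\ip{h_k,\mu}\leq6G\;,
\end{align}
where the last bound uses $\W^2(\mu,\mu^{j-1})\leq G$. The first sum in $\cL_{\mathbf m}$ telescopes for each $j$, and it is at least $(\frac12-4\eps)G$. It remains to choose $f$ such that $\sum_p(H_p-2\Pi_p)\geq-\eps G$.

Test \eqref{eq:test} and Theorem \ref{thm:affine}(iii) with $\rho=\delta_x+\delta_y$, where $e=\{x,y\}$ is an edge. By \eqref{eq:mobility},
\begin{align*}
 \abs{\nabla\phi_{k,i}(e)}^2\leq2\kappa\ell(e)^2\big(u_k(x)+u_k(y)\big)\;,\qquad
 \abs{\nabla h_k(e)}^2\leq8\kappa\ell(e)^2\big(h_k(x)+h_k(y)\big)\;.
\end{align*}
The second inequality shows that $\sqrt{h_k}$ is $\sqrt{8\kappa}$-Lipschitz. Let $\lambda_p=r+\min_C\sqrt{h_k}$. Then $h_k\lesssim\lambda_p^2$ within distance $br$ of $C$, and this neighbourhood contains all shortest paths between points of $C$. Hence, with $B=\Theta^cJ^2\eps^{-3}$,
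\begin{align}\label{eq:B}
 \max_Cu_k\leq B\lambda_p^2\;,\qquad
 \abs{\nabla\phi_{k,i}(e)}\leq B\lambda_p\ell(e)\quad(e\subseteq C)\;,\qquad
 \osc_C\phi_{k,i}\leq B\lambda_pr\;.
\end{align}
Assume that $L\geq4B$. We distinguish two cases.

\emph{Case 1: $\lambda_p\leq r\sqrt{L/B}$.} Take $f_p=\phi_{k,i}|_C$. By \eqref{eq:B} this choice is admissible, $\Pi_p=0$, and $u_k\leq Lr^2$ on $C$. Given $z_p=(\rho,\sigma)$, define $\rho'(x)=\rho(x)+\delta\sum_{y\,:\,Q(x,y)>0}\rho(y)$ for $x\in C$, and $\rho'=0$ elsewhere. By \eqref{eq:test},
\begin{align*}
 \sum_{e\subseteq C}\hrho^{\,\delta}(e)\Psi_{p,e}(\nabla f_p(e))\leq\tfrac12\norm{\nabla\phi_{k,i}}_{\rho'}^2\leq\ip{u_k,\rho'}\leq\ip{u_k,\rho}+\kappa\delta Lr^2\abs\rho\;.
\end{align*}
Thus $H_p-2\Pi_p\geq0$.

\emph{Case 2: $\lambda_p>r\sqrt{L/B}$.} Take $f_p=0$. Since $\lambda_p>2r$, we have $\lambda_p^2\leq4\min_Ch_k$. By \eqref{eq:osc} and \eqref{eq:B},
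\begin{align*}
 H_p-2\Pi_p\geq-3K\mu(C)\osc_C\phi_{k,i}\geq-12KB^{3/2}L^{-1/2}\sum_{x\in C}h_k(x)\mu(x)\;.
\end{align*}

Each point lies in $\lesssim1$ clusters. By \eqref{eq:test}, the total loss is therefore $\lesssim NKB^{3/2}L^{-1/2}G$. It is at most $\eps G$ for $L=\lceil\Theta^cN^2K^2B^3\eps^{-2}\rceil$.
\end{proof}

To bound the payoff from above, let $H_p'$ be defined like $H_p$, except that in the pairing with $\sigma$ the function $\phi_{k,i}$ is replaced by $\min\{\phi_{k,i},\min_C\phi_{k,i}+Lr^2\}$. By \eqref{eq:osc},
\begin{align}\label{eq:clip}
 \abs{H_p-H'_p}\leq\Pi_p\qquad\text{on }Z_p\;.
\end{align}
We call $z\in Z$ \emph{positive} if, for each $p$, the first component of $z_p$ is strictly positive on $C$. At such a point $H_p'$ is differentiable in $z_p$.

\begin{lemma}[Upper bound]\label{lem:upper}
Let $z\in Z$ be positive, $\phi$ monotone and $f$ admissible. Let $g_p$ be the differential of $H_p'(\,\cdot\,;\phi,f)$ at $z_p$. Then $\abs{g_p(a)}\leq Rr^2$ for every atom $a$. If $z^*\in Z$ is the decomposition given by Theorem \ref{thm:local} for a measure $\nu'\in\PX$, and $\W_*=\W(\mu,\nu')$, then
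\begin{align*}
 \cL(z;\phi,f)\leq\ip{\phi_{N,1},\nu-\nu'}+\tfrac12\W_*^2+2\eps(\W_*^2+1)+\sum_pg_p(z_p-z_p^*)\;.
\end{align*}
\end{lemma}

\begin{proof}
Euler's identity and monotonicity give $0\leq s\,\partial_1\Lambda(s,t)\leq\Lambda(s,t)$. Since $\rho(x)+\delta\rho(y)\geq\delta\rho(e)$, the partial derivatives of $\hrho^{\,\delta}(e)$ lie between $0$ and $2\hrho^{\,\delta}(e)/(\delta\rho(e))\leq2\kappa/(\delta\ell(e)^2)$. Moreover $\Psi_{p,e}(\nabla f_p(e))\leq\frac12L^2r^2\ell(e)^2$. Hence $-Rr^2\leq g_p(\delta_x,0)\leq2Lr^2$. On the remaining atoms, $\abs{g_p}\leq2Lr^2$. This proves the first claim.

By \eqref{eq:clip} and convexity,
\begin{align*}
 H_p(z_p)-2\Pi_p\leq H_p'(z_p)-\Pi_p\leq H'_p(z^*_p)-\Pi_p+g_p(z_p-z_p^*)\leq H_p(z^*_p)+g_p(z_p-z_p^*)\;.
\end{align*}
Write $z^*_p=(\rho_p,\sigma_p)$, so that $\ip{f_p,\sigma_p}=\sum_{e\subseteq C}\nabla f_p(e)V_p(e)$. We apply Young's inequality on each edge, and use $\hrho_p^{\,\delta}\geq\hrho_p$, the lower bound for $\Psi_{p,e}$, and \eqref{eq:mobility}. This gives
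\begin{align*}
 H_p(z^*_p)\leq\ip{u_k,\rho_p}-\ip{\phi_{k,i},\sigma_p}+\tfrac12\A(\rho_p,V_p)+2\kappa^2\delta Lr^2\abs{\rho_p}\;.
\end{align*}
Now sum over $p$, and use the three assertions of Theorem \ref{thm:local} together with $2\kappa^2\delta LK\leq\eps$.
\end{proof}

In particular, taking $\nu'=\nu$ shows that $\Phi(z)$ is finite for positive $z$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
It suffices to prove the result with errors $c\eps(\W^2+1)$ in the setting fixed above. Replacing $\eps$ by $\eps/c$ then gives the stated result, with a constant $c_1>c_0$. In this proof, \emph{polynomial} means bounded by a fixed power of $\kappa nUJ/\eps$. Set
\begin{align*}
 \eta=\frac\eps{KR}\;,\qquad\zeta=\Big(3n\sum_pr^2\Big)^{-1}\;,\qquad T=\lceil\eta^{-2}\log(1/\zeta)\rceil\;.
\end{align*}

\emph{The algorithm.} Compute the clusters. For each $p\in\cI$, give weight $1$ to the zero atom and weight $\zeta$ to every other atom. Then repeat the following steps for $t=1,\dots,T$.
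\begin{enumerate}
\item Let $q_p^t$ be the probability vector proportional to the weights, and let $\bar z_p^t=K\mu(C)\sum_aq_p^t(a)\,a$. Define $z^t_p$ in the same way, after rounding $q^t_p$ to a strictly positive probability vector with a fixed polynomial denominator, with $\ell^1$-error at most $\eta\zeta$.
\item Find a monotone $\phi^t$ and an admissible $f^t$ such that $\cL^t:=\cL(z^t;\phi^t,f^t)\geq\Phi(z^t)-\eps$. Find also a sequence $\mathbf m^t$ in $\PX$ from $\mu$ to $\nu$ such that
\begin{align}\label{eq:multiplier}
 \cL_{\mathbf m^t}(z^t;\phi,f)\leq\Phi(z^t)\qquad\text{for all potentials $\phi$ and admissible $f$}\;.
\end{align}
\item Let $g_p^t$ be as in Lemma \ref{lem:upper} for $(z^t,\phi^t,f^t)$. Multiply the weight of each atom $a$ by $1-\eta\, l_p^t(a)$, where $l^t_p(a)=g^t_p(a)/(Rr^2)\in[-1,1]$.
\end{enumerate}
Let $\bar\cL$, $\bar{\mathbf m}$ and $\bar\phi$ be the averages of $\cL^t$, $\mathbf m^t$ and $\phi^t_{N,1}$ over $t$. The output is
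\begin{align*}
 w=2\bar\cL\;,\qquad\mu^j=\bar m_{jN/J}\;,\qquad\psi=\bar\phi/(1+12\eps)\;.
\end{align*}

\emph{Implementation of the second step.} For fixed $z$, the payoff is the sum of a function of $\phi$ and one function of each $f_p$. Each of these maximisation problems has the form required in Theorem \ref{thm:flow}. Indeed, $\min\{u_k,Lr^2\}=Lr^2-(Lr^2-u_k)_+$, and $\Psi_{p,e}$ is convex and piecewise linear with $2L/\delta$ kinks. An oscillation over $C$ is expressed by two extra variables, constrained to lie above and below all values on $C$.

The problem for $\phi$ has polynomial integer data after scaling, so we can solve it exactly. Let $m^t_k\geq0$ be the multipliers of the constraints $\phi_{k,1}\geq\phi_{k+1,0}$. Linear programming duality gives \eqref{eq:multiplier}. Adding the same arbitrary constant to $\phi_{k,0}$ and $\phi_{k,1}$ in \eqref{eq:multiplier} shows that $\abs{m^t_k}=\abs{m^t_{k-1}}$. Hence $m_k^t\in\PX$.

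In the problems for the $f_p$, we first round the coefficients $\hrho^{\,\delta}(e)$. Since $\Psi_{p,e}(\nabla f_p(e))$ is polynomially bounded on admissible functions, a polynomial denominator makes the total loss at most $\eps$.

All of $N,K,L,1/\delta,R,T$ are at most $(\Theta J/\eps)^c$, and $\sum_C\abs C\lesssim n$. The linear programmes in all rounds together therefore have size at most $n(\Theta J/\eps)^c$. This gives the running time. Allowing logarithmically many repetitions of each call gives the stated probability of success.

\emph{Correctness.} Apply Lemma \ref{lem:lower} to $\bar{\mathbf m}$, insert the resulting $(\phi,f)$ in \eqref{eq:multiplier}, and average over $t$. The Lagrangian is the sum of an affine function of $\mathbf m$ and a term that does not depend on $\mathbf m$. Therefore
\begin{align}\label{eq:final-lower}
 \bar\cL+\eps\geq\frac1T\sum_t\cL_{\mathbf m^t}(z^t;\phi,f)=\frac1T\sum_t\cL_{\bar{\mathbf m}}(z^t;\phi,f)\geq(\tfrac12-5\eps)\,G(\bar{\mathbf m})\;.
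\end{align}

For the opposite bound we use the second order regret estimate of \cite{CMS07}, whose short proof we recall. Fix $p$. The total weight is initially at most $\exp(3n\zeta)$, and in round $t$ it is multiplied by at most $\exp(-\eta\ip{l^t_p,q^t_p})$. The weight of an atom $a$ is multiplied by at least $\exp(-\eta l^t_p(a)-\eta^2l^t_p(a)^2)$. We compare the two after $T$ rounds. Since $l_p^t(0)=0$ and $\log(1/\zeta)\leq\eta^2T$, we obtain
\begin{align*}
 \frac1T\sum_t\big(\ip{l^t_p,q^t_p}-l_p^t(a)\big)\leq2\eta\,\mathbf 1_{\{a\neq0\}}+3n\zeta\eta\;.
\end{align*}
Let $\nu'$, $z^*$ and $\W_*$ be as in Lemma \ref{lem:upper}. Multiply the last inequality by $K\mu(C)Rr^2$, average over $a$ with the convex coefficients of $z_p^*$, and sum over $p$. By Theorem \ref{thm:local}(iii),
\begin{align*}
 \frac1T\sum_t\sum_pg_p^t(\bar z^t_p-z_p^*)\leq2\eta R\sum_pr^2\norm{z^*_p}+\eta KR\leq3\eps(\W_*^2+1)\;.
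\end{align*}
Replacing $\bar z^t$ by $z^t$ changes the left-hand side by at most $\eps$. Lemma \ref{lem:upper} now yields
\begin{align}\label{eq:final-upper}
 \bar\cL\leq\ip{\bar\phi,\nu-\nu'}+(\tfrac12+6\eps)\,\W^2(\mu,\nu')+6\eps\qquad\text{for all }\nu'\in\PX\;.
\end{align}
Recall that $G(\bar{\mathbf m})\geq\W^2$. Combining \eqref{eq:final-lower} with \eqref{eq:final-upper} for $\nu'=\nu$ gives (i) and (ii). Combining them for general $\nu'$ and dividing by $1+12\eps$ gives (iii).
\end{proof}

\section{The Kantorovich distance on weighted graphs}
\label{sec:W2}

Finally, we turn to the classical problem. Consider a connected undirected graph with vertex set $\Y$ and $m\geq2$ edges, whose lengths are integers in $[1,U]$. Let $\mathsf d$ be its shortest path metric, and let $W_2$ be the associated Kantorovich distance.

\begin{theorem}[$W_2$ in almost linear time]\label{thm:W2}
Let $\eps\in(0,\frac12]$, and let $\mu,\nu\in\PY$ have a common denominator at most $U$. In time $m^{1+o(1)}(\eps^{-1}\log U)^{O(1)}$ and with probability at least $1-1/m$, one can compute $W_2(\mu,\nu)$ within a factor $1+\eps$, together with a function $\psi\in\R^\Y$ such that
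\begin{align*}
 \ip{\psi,\nu}+\sum_{x\in\Y}\mu(x)\min_{y\in\Y}\big(\tfrac12\mathsf d(x,y)^2-\psi(y)\big)\geq(1-\eps)\,\tfrac12W_2^2(\mu,\nu)\;.
\end{align*}
\end{theorem}

Thus $\psi$ is a nearly optimal Kantorovich potential. The algorithm does not produce a coupling.

For the proof we regard each edge as a line segment and discretise it by finite volumes. The comparison of $W_2$ with the harmonic mean follows an idea of Gigli and Maas \cite{GiMa13}. A uniform subdivision would need too many cells, so we let the cells grow geometrically towards the middle of each edge.

We may assume that $\eps$ is small. Let $q=\lceil\eps^{-2}\rceil$, and let $P\geq q/\eps$ be an integer to be fixed below. Multiply all lengths by $S=\lceil PmU/\eps\rceil$, which only rescales the problem. For an edge of length $\mathsf l$, let $j$ be maximal with $2P(2^{j+1}-1)\leq\mathsf l$. Cut the edge into consecutive \emph{blocks} of $P$ cells each, where the cells of the successive blocks have the \emph{nominal sizes}
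\begin{align*}
 1,\,2,\,4,\,\dots,\,2^j,\,2^j,\,\dots,\,4,\,2,\,1\;.
\end{align*}
The true length $a(x)$ of a cell $x$ is its nominal size times a factor in $[1,3)$, chosen so that the cells fill the edge. Replace each vertex $v$ of degree $k$ by a path of $k$ \emph{copies}, and join each copy to the nearest cell of a different edge at $v$. Copies have nominal size $1$ and $a=1$, and we identify $v$ with one of them.

Let $\X\supseteq\Y$ be the set of cells and copies. For neighbours $x,y$, set $Q(x,y)=a(x)^{-2}$, and let $\ell(\{x,y\})$ be the smaller of the two nominal sizes. These rates are reversible with respect to $\pi\propto a^2$, and we obtain a $(36,SU)$-triple with $n=O(mP\log(SU))$ points. We use the harmonic mean, so that
\begin{align}\label{eq:harmonic}
 \frac1{\hrho(\{x,y\})}=\frac12\Big(\frac{a(x)^2}{\rho(x)}+\frac{a(y)^2}{\rho(y)}\Big)\;.
\end{align}

\begin{lemma}\label{lem:compare}
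For all $\alpha,\beta\in\PY$ we have $W_2(\alpha,\beta)\leq\W(\alpha,\beta)\leq(1+c\eps)W_2(\alpha,\beta)$.
\end{lemma}

\begin{proof}
Let $g\in\R^\Y$ and $s>0$. For a point $z$ on one of the segments, put
\begin{align*}
 g_t(z)=\min_{v\in\Y}\Big(g(v)+\frac{\mathsf d(v,z)^2}{2(t+s)}\Big)\;.
\end{align*}
This function is Lipschitz in $(t,z)$ and non-increasing in $t$. It satisfies $\partial_tg_t+\frac12\abs{g_t'}^2=0$ almost everywhere on each segment. Let $\phi_t(x)$ be the mean of $g_t$ over $x$ if $x$ is a cell, and let $\phi_t(x)=g_t(v)$ if $x$ is a copy of $v$.

We claim that $\phi$ is a subsolution. Two neighbours $x,y$ touch in a point $z$. If $x$ is a cell, let $\omega$ be the affine function on $x$ that equals $1$ at $z$ and $0$ at the other end, and let $b_{xy}$ be the mean of $\omega\abs{g_t'}^2$ over $x$. If $x$ is a copy, let $b_{xy}=0$. For a cell we have $\abs{\phi_t(x)-g_t(z)}=\abs{\int_x\omega g_t'}$. In both cases, therefore, $\abs{\phi_t(x)-g_t(z)}\leq a(x)\sqrt{b_{xy}/2}$. By Cauchy--Schwarz and \eqref{eq:harmonic},
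\begin{align*}
 \hrho(\{x,y\})\,\abs{\phi_t(x)-\phi_t(y)}^2\leq\rho(x)b_{xy}+\rho(y)b_{yx}\;.
\end{align*}
Since $\sum_yb_{xy}\leq-2\dot\phi_t(x)$, summation over the edges proves the claim. Now apply Theorem \ref{thm:duality}, use $g_0\leq g$ on $\Y$, and let $s\to0$. This gives
\begin{align*}
 \tfrac12\W^2(\alpha,\beta)\geq\sum_y\beta(y)\min_v\big(g(v)+\tfrac12\mathsf d(v,y)^2\big)-\ip{g,\alpha}\;.
\end{align*}
The lower bound follows by Kantorovich duality.

For the upper bound, by convexity of $\W^2$ and the triangle inequality, it suffices to show that $\W(\delta_v,\delta_{v'})\leq(1+c\eps)\mathsf l$ for each edge $\{v,v'\}$ of length $\mathsf l$. By \eqref{eq:diameter}, the distance from $\delta_v$ to the measure with mass $1/q$ on each of the first $q$ cells is $O(m+q)=O(\eps\mathsf l)$. The same holds at the other end.

We move this measure along the edge, one cell at a time, by linear interpolation. A step involves $q+1$ consecutive cells, and the flux between adjacent ones is $1/q$. If $\bar a$ is the largest of their lengths, then by \eqref{eq:harmonic} the action at time $t$ is at most $\bar a^2\big(1+\frac1{2qt(1-t)}\big)$. The step therefore has length at most $(1+3\eps)\bar a$. Among the steps that start in a given block, at most $q$ reach into the next block. For these, $\bar a$ is at most twice the length of the first cell, and for all others it equals that length. The total length is thus at most $(1+3\eps)(1+q/P)\mathsf l\leq(1+c\eps)\mathsf l$.
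\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:W2}]
We may assume that $\mu\neq\nu$. Then $W_2^2(\mu,\nu)\geq S^2/U\geq1$. An edge of the triple with $\ell(e)=2^j\geq2$ is separated from $\Y$, on either side, by a block of nominal size $2^{j-1}$. Hence the triple is $(2/P)$-graded around $\mu$. Since $\Theta=O(\log(PmU/\eps))$, we can choose $P=(\eps^{-1}\log(mU))^{O(1)}$ such that $2/P\leq\eps\Theta^{-c_1}$. Theorem \ref{thm:main} with $J=1$ then applies, and it runs in the stated time.

By Lemma \ref{lem:compare} we have $\W(\mu,\nu)\geq1$, and the number $w$ approximates $W_2^2(\mu,\nu)$ within a factor $1+c\eps$. Next, restrict the function in Theorem \ref{thm:main}(iii) to $\Y$, and divide it by the square of the factor in Lemma \ref{lem:compare}. The resulting function $\psi$ satisfies
\begin{align*}
 \ip{\psi,\nu}+\tfrac12W_2^2(\mu,\nu')-\ip{\psi,\nu'}\geq(1-c\eps)\,\tfrac12W_2^2(\mu,\nu)\qquad\text{for all }\nu'\in\PY\;.
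\end{align*}
The minimum of the left-hand side over $\nu'$ is the expression in the theorem. Replacing $\eps$ by $\eps/c$ completes the proof.
\end{proof}

\end{document}
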